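\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\setlist[enumerate]{label=(\roman*),leftmargin=2.5em}
\newcommand{\R}{\mathbb R}
\newcommand{\Cplx}{\mathbb C}
\newcommand{\dbar}{\overline\partial}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[A sharp lower bound for the density of states]{A sharp lower bound for the density of states of weighted complex Laplacians and twisted Dirac operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

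\begin{abstract}
We show that no weight on $\Cplx^n$, and more generally no gauge field coupled to a Dirac operator, can push the density of states below its value for the zero field, when this density is tested against convex functions. In other words, Weyl's law for the Riesz means of order one is a lower bound uniformly over all bundles and connections. This gives the Vafa--Witten inequality for eigenvalue sums with the sharp asymptotic constant, and it proves the paramagnetic inequality of Hogreve, Schrader and Seiler in the thermodynamic limit, for arbitrary fields and in every dimension. For a plurisubharmonic weight, it follows that boundedness of the $\dbar$-Neumann operator on $(0,1)$-forms forces the Bergman space to have positive density. The proof combines an index theorem with a sharp multilinear trace inequality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

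Let $\varphi\colon\Cplx^n\to\R$ be of class $C^2$, and let $L^2_{0,q}(\Cplx^n,e^{-\varphi})$ be the space of forms $u=\sum'_{|J|=q}u_J\,d\overline z_J$ with $\|u\|_\varphi^2\coloneqq\sum'_J\int|u_J|^2e^{-\varphi}<\infty$. The \emph{complex Laplacian}
$$\square^\varphi_{0,q}\coloneqq\dbar\,\dbar^*_\varphi+\dbar^*_\varphi\dbar$$
is self-adjoint and nonnegative on this space, and the smooth forms of compact support are a core for its quadratic form. Its inverse on the orthogonal complement of its kernel is the \emph{$\dbar$-Neumann operator} $N^\varphi_{0,q}$. Thus $\|N^\varphi_{0,q}\|\le1/\mu$ means that $\square^\varphi_{0,q}$ has no spectrum in $(0,\mu)$. The kernel of $\square^\varphi_{0,0}$ is the Bergman space $A^2(\Cplx^n,e^{-\varphi})$, whose reproducing kernel on the diagonal will be written $K_\varphi$. For plurisubharmonic $\varphi$, the Kohn--Morrey--H\"ormander formula gives
\begin{equation}\label{eq:km}
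 \|\dbar u\|_\varphi^2+\|\dbar^*_\varphi u\|_\varphi^2\ge\sideset{}{'}\sum_{|J|=q}\|\dbar u_J\|_\varphi^2 .
\end{equation}
All of this can be found in \cite{Has}.

Berger and Haslinger \cite{BH} found several obstructions to the compactness of $N^\varphi_{0,q}$. Two of them rest on a large supply of forms of low energy. In \cite[Theorem~3.1]{BH} the Bergman space is assumed to have infinite dimension, and in \cite[Theorem~5.1]{BH} this is deduced from a doubling condition. The question behind these hypotheses is how much low spectrum an \emph{arbitrary} weight must have. Its natural setting is that of Dirac operators.

Let $M$ be a Riemannian manifold of dimension $d$. Consider a formally self-adjoint differential operator $D$ of first order on a Hermitian vector bundle of rank $r=r(D)$ over $M$, with smooth principal symbol and locally bounded term of order zero, and put $c(df)\coloneqq i[D,f]$. We call $D$ a \emph{Dirac operator} if
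\begin{equation}\label{eq:dirac}
 c(\xi)^2=|\xi|^2\quad(\xi\in T^*M)\qquad\text{and}\qquad D\Gamma=(-1)^{d+1}\Gamma D,
\end{equation}
where $\Gamma\coloneqq c(\xi_1)\dotsm c(\xi_d)$ for a local orthonormal coframe. The spin Dirac operator twisted by any unitary connection is an example. On $\R^d$ it reads
\begin{equation}\label{eq:DA}
 D_A\coloneqq\sum_{j=1}^d\gamma_j\otimes(-i\partial_j-A_j),
\end{equation}
with anticommuting Hermitian involutions $\gamma_j$ and Hermitian matrix functions $A_j$. For scalar $A_j$, the square $D_A^2$ is the \emph{Pauli operator}. Another example, with $d=2n$ and $r=2^n$, is
\begin{equation}\label{eq:Dphi}
 D^\varphi\coloneqq2e^{-\varphi/2}(\dbar+\dbar^*_\varphi)e^{\varphi/2}.
\end{equation}
Here $\Gamma$ is a constant multiple of $(-1)^q$, and $(D^\varphi)^2$ is unitarily equivalent to $4\bigoplus_q\square^\varphi_{0,q}$.

For a relatively compact open set $\Omega\subseteq M$, let $D^2_\Omega$ be the operator defined by the form $\|Du\|^2$ on $H^1_0(\Omega)$. It has compact resolvent. If $M$ is closed, we allow $\Omega=M$. The number of eigenvalues of an operator $K$ below $\lambda$ is denoted by $\cN(\lambda;K)$, and its essential spectrum by $\sigma_e(K)$.

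\begin{rem}\label{rem:intro}
The question has been asked in three forms.

(i) It is an old conjecture that a magnetic Dirac operator never has compact resolvent. See \cite{HNW,HH,Gan,Has2} for the problem and for results under conditions on the field.

(ii) Vafa and Witten \cite{VW} used the index theorem to bound the eigenvalues of twisted Dirac operators on a closed manifold from above, independently of the connection; see also \cite{Ati}. Their bound has the order of growth of Weyl's law, but not its constant.

(iii) Hogreve, Schrader and Seiler \cite{HSS} conjectured the \emph{paramagnetic inequality}
\begin{equation}\label{eq:hss}
 \tr e^{-t(D_A^2+V)}\ge\tr e^{-t(D_0^2+V)}
\end{equation}
for all fields and all scalar potentials $V$. Avron and Simon \cite{AS} disproved it with a potential that confines the particle to a ring around the field. The example leaves open the case without a potential, which is the one relevant to fermion determinants. There, Brydges, Fr\"ohlich and Seiler \cite{BFS} proved an inequality for the determinant itself on the lattice. For fields that are constant or vary slowly, semiclassical asymptotics are known in terms of Landau levels \cite{LSY,ES}, and paramagnetism can be read off from them. These methods do not apply to general fields.
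\end{rem}

\section{Overview of the results}

Throughout, a function $g\colon\R\to[0,\infty)$ is called \emph{admissible} if it is convex and tends to $0$ at $+\infty$. Examples are $(E-\lambda)_+$, $e^{-t\lambda}$ and $\log(1+e^{t(E-\lambda)})$. Our main result, Theorem~\ref{thm:main}, says that
$$\liminf_{h\to0}\;\inf_D\;\frac{h^d}{r(D)}\tr g(h^2D^2_\Omega+V)\ \ge\ \frac1{(2\pi)^d}\int_{T^*\Omega}g\big(|\xi|^2+V(x)\big)\,dx\,d\xi$$
for every admissible $g$. The right side is the Weyl term, so it cannot be improved. The point is that the infimum is taken \emph{before} the limit: the rank, the size of the field and its oscillation may all depend on $h$ in any way. In particular \eqref{eq:hss}, although false, holds to leading order uniformly in the field. For the weighted problem we obtain
\begin{equation}\label{eq:weighted}
 \liminf_{|Q|\to\infty}\;\inf_\varphi\;\frac1{|Q|}\sum_{q=0}^n\tr\big(E-\square^\varphi_{0,q;Q}\big)_+\ \ge\ \frac{2^nE^{n+1}}{\pi^n(n+1)!}\qquad(E>0),
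\end{equation}
where $Q$ runs through cubes, the subscript indicates Dirichlet conditions, and $\varphi$ runs through all real $C^2$ functions.

The proof has two parts. An index theorem shows that a certain $d$-linear expression in the Clifford matrices has a density which does not depend on the field. A trace inequality then bounds this expression by $\tr g(D^2)$, with constant one. The trace inequality is proved in Section~\ref{sec:trace} by function theory in the unit disc, and the main theorem in Section~\ref{sec:index}.

In Section~\ref{sec:euclid} we draw consequences on $\R^d$ that have no error term. Every periodic field increases the pressure of the free Fermi gas, in the weak sense, at all temperatures and chemical potentials. Moreover $\tr(e^{-tD_A^2}-e^{-tD_0^2})\ge0$ for all smooth $A$ of compact support, which is the case $V=0$ of \eqref{eq:hss}. The conjecture in Remark~\ref{rem:intro}(i) follows as well.

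Section~\ref{sec:weights} returns to the $\dbar$-Neumann operator. For plurisubharmonic $\varphi$, boundedness of $N^\varphi_{0,1}$ implies that the Bergman space has positive density, and compactness implies that its density tends to infinity. The obstruction for decoupled weights holds without any doubling condition. We do not give a characterization of compactness.

\section{A trace inequality for convex functions}\label{sec:trace}

For a continuous function $g$ on $\R$, let $\overline g(a_1,\dotsc,a_k)$ be the mean value of $g(t_1a_1+\dotsb+t_ka_k)$ over the simplex $t_j\ge0$, $\sum t_j=1$. By the Hermite--Genocchi formula, the divided difference of $f\in C^{k-1}$ at $a_1,\dotsc,a_k$ is
\begin{equation}\label{eq:hg}
 f[a_1,\dotsc,a_k]=\frac1{(k-1)!}\,\overline{f^{(k-1)}}(a_1,\dotsc,a_k).
\end{equation}
Let $H=\sum_aa\,\Pi_a$ be the spectral decomposition of a Hermitian matrix. For arbitrary matrices $U_j$ of the same size, put
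$$T_g(U_1,\dotsc,U_k)\coloneqq\sum_{a_1,\dotsc,a_k}\overline g(a_1,\dotsc,a_k)\tr\big(\Pi_{a_1}U_1\dotsm\Pi_{a_k}U_k\big).$$

\begin{thm}\label{thm:trace}
If $g$ is convex and nonnegative, then, for every $k\ge1$,
$$|T_g(U_1,\dotsc,U_k)|\le\|U_1\|\dotsm\|U_k\|\,\tr g(H).$$
\end{thm}

\begin{proof}
On a compact interval, $g$ is a uniform limit of combinations, with nonnegative coefficients, of $1$ and of functions $(\pm(a-E))_+$ in which $E$ is not an eigenvalue of $H$. The case $g=1$ is clear. Replacing $H$ by $\pm(H-E)$, we may therefore assume that $g(a)=a_+$ and that $H$ is invertible.

We may also assume that all $U_j$ are equal to one contraction $U$. Indeed, if $\|U_j\|\le1$, pass to $H\otimes1_k$ and $U\coloneqq\sum_jU_j\otimes e_{j,j+1}$, where the $e_{j,l}$ are matrix units with indices modulo $k$. This multiplies both $T_g$ and $\tr g(H)$ by $k$, because $T_g$ is invariant under cyclic permutations.

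For $|\zeta|<1$ let $R\coloneqq(1-\zeta U)^{-1}$. If $v=Rw$, then $2\re\langle v,w\rangle-|w|^2=|v|^2-|\zeta Uv|^2\ge0$. Thus
\begin{equation}\label{eq:accretive}
 \re\langle Rw,w\rangle\ge\tfrac12|w|^2 .
\end{equation}
If $RHv=zv$ with $v\ne0$, then $z\langle v,Hv\rangle=\langle RHv,Hv\rangle$ has positive real part, so $\re z\ne0$. Let $X$ be the spectral subspace of $RH$ for the right half plane. As no eigenvalue crosses the imaginary axis, $\dim X$ equals the number $\nu$ of positive eigenvalues of $H$, and
$$\Phi(\zeta)\coloneqq\tr(RH|_X)$$
is holomorphic in the unit disc, with $\Phi(0)=\tr H_+$. We claim that
\begin{equation}\label{eq:half}
 \re\Phi(\zeta)\ge\tfrac12\Phi(0).
\end{equation}

For $0\ne v\in X$, the vector $v(t)\coloneqq e^{-tRH}v$ tends to $0$ as $t\to+\infty$, and $\frac d{dt}\langle Hv(t),v(t)\rangle\le-|Hv(t)|^2$ by \eqref{eq:accretive}. Hence $\langle Hv,v\rangle>0$. So $X$ has a basis $e_1,\dotsc,e_\nu$ with $\langle He_j,e_l\rangle=\delta_{jl}$ for which the vectors $He_j$ are pairwise orthogonal. Computing the trace in this basis, we get
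$$\re\Phi(\zeta)=\sum_j\re\langle RHe_j,He_j\rangle\ge\frac12\sum_j|He_j|^2 .$$
The numbers $|He_j|^{-2}$ are the eigenvalues of the compression of $H^{-1}$ to $HX$. By the min-max principle they are, once ordered, at most the $\nu$ largest eigenvalues of $H^{-1}$. The latter are the reciprocals of the positive eigenvalues of $H$. Therefore $\sum_j|He_j|^2\ge\tr H_+$, which proves \eqref{eq:half}.

Write $\Phi(\zeta)=\sum c_k\zeta^k$. Carath\'eodory's inequality, applied to the function $2\Phi-\Phi(0)$ of nonnegative real part, gives $|c_k|\le\Phi(0)$. It remains to identify $c_k$. The eigenvalues of $RH$ are the zeros of
$$\det\big(z(1-\zeta U)-H\big)=\det(z-H)\det\big(1-\zeta z(z-H)^{-1}U\big).$$
Take a contour in the right half plane around the positive eigenvalues of $H$. For small $\zeta$, the argument principle and an integration by parts yield
\begin{align*}
 \Phi(\zeta)-\Phi(0)&=-\frac1{2\pi i}\oint\log\det\big(1-\zeta z(z-H)^{-1}U\big)\,dz\\
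 &=\sum_{k\ge1}\frac{\zeta^k}{2\pi ik}\oint z^k\tr\big((z-H)^{-1}U\big)^k\,dz .
\end{align*}
Now $\frac1{2\pi i}\oint z^k\prod_{j=1}^k(z-a_j)^{-1}dz$ is the divided difference of $a\mapsto a_+^k$, which equals $k\,\overline g(a_1,\dotsc,a_k)$ by \eqref{eq:hg}. Hence $c_k=T_g(U,\dotsc,U)$.
\end{proof}

\begin{cor}\label{cor:deriv}
Let $K$ be self-adjoint and bounded below, with compact resolvent. Let $B_1,\dotsc,B_k$ be bounded and self-adjoint, and let $F\in C^\infty(\R)$ vanish near $+\infty$. Then $\psi(s)\coloneqq\tr F(K-\sum s_jB_j)$ is smooth on $\R^k$, and
\begin{equation}\label{eq:deriv}
 |\partial_1\dotsm\partial_k\psi(0)|\le\|B_1\|\dotsm\|B_k\|\int_\R\tr(E-K)_+\,|F^{(k+2)}(E)|\,dE .
\end{equation}
If $g\coloneqq(-1)^kF^{(k)}$ is convex, then the integral equals $\tr g(K)$.
\end{cor}

\begin{proof}
First let $K=H$ be a matrix. If $f$ is a polynomial, then by \eqref{eq:hg}
$$\frac{d^k}{ds^k}\tr f(H+sB)\Big|_{s=0}=\frac{(k-1)!}{2\pi i}\oint f'(z)\tr\big((z-H)^{-1}B\big)^kdz=T_{f^{(k)}}(B,\dotsc,B),$$
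where the contour surrounds the whole spectrum. By approximation, the outer terms agree for all smooth $f$. By polarization, $(-1)^k\partial_1\dotsm\partial_k\psi(0)$ is the average of $T_{F^{(k)}}$ over all orderings of $B_1,\dotsc,B_k$. Since
$$F^{(k)}(a)=\int_\R(E-a)_+F^{(k+2)}(E)\,dE,$$
Theorem~\ref{thm:trace} gives \eqref{eq:deriv}. The same formula proves the last assertion.

In general, compress all operators to the span of the first $\nu$ eigenvectors of $K$. The eigenvalues of the compression of $K-\sum s_jB_j$ decrease to those of this operator as $\nu\to\infty$, so the corresponding functions $\psi_\nu$ tend to $\psi$ pointwise. The matrix case, used at every base point and for every order, bounds all derivatives of $\psi_\nu$ locally uniformly in $s$ and uniformly in $\nu$. Hence $\psi_\nu\to\psi$ in $C^\infty$, and \eqref{eq:deriv} passes to the limit.
\end{proof}

\begin{rem}
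(i) For $g(a)=e^{-ta}$, Theorem~\ref{thm:trace} follows from H\"older's inequality for Schatten norms. In this form it is the standard estimate for heat kernel Chern characters \cite{GS}. For $k=2$ it follows from the Hermite--Hadamard inequality.

(ii) When all $U_j$ equal one Hermitian matrix, the theorem is closely related to Stahl's proof of the Bessis--Moussa--Villani conjecture \cite{Sta} and to the tracial joint spectral measures of Hein\"avaara \cite{Hei}. Sums of eigenvalues of a matrix pencil in a half plane also appear in Hein\"avaara's work. The positivity of $H$ on $X$ is Lyapunov's argument from the inertia theorem \cite{OS}.
\end{rem}

\section{A lower bound obtained from index theory}\label{sec:index}

\begin{thm}\label{thm:main}
Let $\Omega$ be a relatively compact open subset of a Riemannian manifold $M$ of dimension $d$, let $V\colon M\to\R$ be continuous, and let $g$ be admissible. Then
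\begin{equation}\label{eq:main}
 \liminf_{h\to0}\;\inf_D\;\frac{h^d}{r(D)}\tr g(h^2D^2_\Omega+V)\ \ge\ \frac1{(2\pi)^d}\int_{T^*\Omega}g\big(|\xi|^2+V(x)\big)\,dx\,d\xi,
\end{equation}
where $D$ runs through all Dirac operators on all Hermitian vector bundles over $M$.
\end{thm}

We first treat a model case. Let $0\le\eta\le1/(2d)$, and let $\mathfrak D_\eta$ be the class of all operators on $L^2(\R^d,\Cplx^r)$, with $r$ arbitrary, of the form
\begin{equation}\label{eq:model}
 D=-\frac i2\sum_{j=1}^d\big(\gamma^j\partial_j+\partial_j\gamma^j\big)+W,\qquad\gamma^j(x)=\sum_{k=1}^da_{jk}(x)\gamma_k .
\end{equation}
Here the $\gamma_k$ are constant anticommuting Hermitian involutions, and $a$ is a real Lipschitz matrix function with $\|a(x)-1\|\le\eta$. The matrix function $W$ is bounded and Hermitian, and $W\Gamma=(-1)^{d+1}\Gamma W$ for $\Gamma=\gamma_1\dotsm\gamma_d$. No bound on $W$ or on the Lipschitz constant of $a$ is fixed.

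\begin{prop}\label{prop:cube}
If $Q$ is an open cube of side $L$, then
$$\liminf_{L\to\infty}\;\inf_{D\in\mathfrak D_\eta}\frac{\tr(1-D^2_Q)_+}{rL^d}\ \ge\ \frac{(1+\eta)^{-d}}{(2\pi)^d}\int_{\R^d}(1-|\xi|^2)_+\,d\xi .$$
\end{prop}

\begin{proof}
Fix $0<\sigma<1/4$ and a smooth convex function $g$ with $0\le g(\lambda)\le(1-4\sigma-\lambda)_+$. Define
$$F(\lambda)\coloneqq\pi^{-d}\int_{\R^d}g(\lambda+|\xi|^2)\,d\xi,\qquad G(\lambda)\coloneqq\int_{\R^d}F(\lambda+|\xi|^2)\,d\xi .$$
Both functions are smooth and vanish for $\lambda\ge1-4\sigma$. Polar coordinates in $\R^{2d}$ give $G(\lambda)=\frac1{(d-1)!}\int_0^\infty g(\lambda+t)t^{d-1}dt$, so that
\begin{equation}\label{eq:Gg}
 (-1)^dG^{(d)}=g .
\end{equation}
We use the parameters $\ell\coloneqq L^{1/5}$ and $\omega\coloneqq\ell^{-2}$, and take $L$ large. All constants below, including those in $O(\cdot)$ and the threshold for $L$, depend only on $d$, $\sigma$ and $g$.

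\smallskip
\emph{Step 1: an index identity.}
Choose anticommuting Hermitian involutions $\beta_0,\dotsc,\beta_d$ on some $\Cplx^p$. From now on functions take values in $\Cplx^r\otimes\Cplx^p$. The matrices $b_j\coloneqq i\gamma_j\otimes\beta_0\beta_j$, $1\le j\le d$, are commuting Hermitian involutions. For $j\ge1$, conjugation by $\beta_j$ changes the sign of $b_j$ and fixes the others. So each of their joint eigenspaces has dimension $m\coloneqq2^{-d}rp$. Put
$$\varepsilon\coloneqq b_1\dotsm b_d,\qquad B_j(x)\coloneqq i\gamma^j(x)\otimes\beta_0\beta_j,\qquad B\coloneqq B_1+\dotsb+B_d,$$
and write $\str(\cdot)\coloneqq\tr(\varepsilon\,\cdot)$. The $B_j$ are Hermitian, and $\|B_j\|\le1+\eta$. The involution $\varepsilon$ is a multiple of $\Gamma\otimes\beta_0^d\beta_1\dotsm\beta_d$. It anticommutes with $\beta_1,\dotsc,\beta_d$ and with each $\gamma_k\otimes\beta_0$, so it commutes with the $B_j$. Since $D\Gamma=(-1)^{d+1}\Gamma D$, it also anticommutes with $D\otimes\beta_0$.

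For $y\in\R^d$ let $V_y(x)\coloneqq\omega^2|x-y|^2$ and
$$\cD\coloneqq D\otimes\beta_0+\omega\sum_{j=1}^d(x_j-y_j)\beta_j .$$
This operator anticommutes with $\varepsilon$. From $[D,x_j]=-i\gamma^j$ we get
\begin{equation}\label{eq:square}
 \|\cD u\|^2=\|Du\|^2+\langle V_yu,u\rangle-\omega\langle Bu,u\rangle .
\end{equation}
Let $\cD_0$ be the operator obtained for $a=1$ and $W=0$. Its square is the harmonic oscillator $-\Delta+V_y-\omega\sum b_j$. Its kernel consists of a Gaussian times the vectors on which every $b_j$ equals $1$. So $\cD_0$ has compact resolvent, and its index from $\{\varepsilon=1\}$ to $\{\varepsilon=-1\}$ is $m$. The difference $\cD-\cD_0$ is $\cD_0$-bounded with relative bound at most $\eta\sqrt d<1$. Hence $\cD$ is self-adjoint on the same domain and has compact resolvent. The linear homotopy shows that its index is $m$ as well.

Let $K_y\coloneqq\cD^2+\omega B$. By \eqref{eq:square}, this is the operator with form $\|Du\|^2+\langle V_yu,u\rangle$. Each nonzero eigenvalue of $\cD^2$ has the same multiplicity in the two eigenspaces of $\varepsilon$. Therefore
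\begin{equation}\label{eq:index}
 \str F(K_y-\omega B)=mF(0).
\end{equation}

Let $Q_x$ be the cube of side $\ell$ centered at $x$, and put $P_x\coloneqq D^2_{Q_x}\otimes1$ and $P\coloneqq D^2_Q\otimes1$. Suppose that $K$ is one of the operators $K_y$ or $P_x$, and that $f$ is smooth and vanishes near $+\infty$. As $K$ commutes with $\varepsilon$ and with the $\beta_j$, conjugation by $\beta_j$ shows that $\str f(K-\sum s_jB_j)$ is odd in each variable $s_j$. Consequently the derivatives of order less than $d$ of $s\mapsto\str f(K-sB)$ vanish at $0$, and
\begin{equation}\label{eq:J}
 J(f,K)\coloneqq\frac1{d!}\frac{d^d}{ds^d}\str f(K-sB)\Big|_{s=0}=\partial_1\dotsm\partial_d\str f\Big(K-\sum_js_jB_j\Big)\Big|_{s=0}.
\end{equation}
Corollary~\ref{cor:deriv}, applied in each eigenspace of $\varepsilon$, and \eqref{eq:Gg} now give
\begin{equation}\label{eq:key}
 |J(G,P_x)|\le(1+\eta)^d\tr g(P_x).
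\end{equation}

\smallskip
\emph{Step 2: freezing the potential.}
Let $|s|\le\sigma/(2d)$, so that $\|sB\|\le\sigma$. We compare the functions
$$u(s)\coloneqq\str F(K_y-sB),\qquad v(s)\coloneqq\ell^{-d}\int_{\R^d}\str F\big(P_x+V_y(x)-sB\big)\,dx,$$
where $V_y(x)$ is a constant on $Q_x$. Errors will be measured by
$$Z(y)\coloneqq\ell^{-d}\int_{|x-y|\le1/\omega}\cN(1-\sigma;P_x)\,dx .$$
Restrict all operators to one eigenspace of $\varepsilon$, and let
$$n(\lambda)\coloneqq\ell^{-d}\int_{\R^d}\cN\big(\lambda;P_x+V_y(x)-sB\big)\,dx .$$
Since $P_x\ge0$, we have $n(1-2\sigma)\le Z(y)$. We claim that
\begin{equation}\label{eq:bracket}
 n(\lambda-C/\ell)\le\cN(\lambda;K_y-sB)\le(1+C\ell^{-1/2})\,n(\lambda+C/\ell)\qquad(\lambda\le1).
\end{equation}

For the first inequality, impose Dirichlet conditions on the disjoint cubes $Q_x$ with $x\in x_0+\ell\mathbb Z^d$, and average over $x_0$.

For the second, use the overlapping cubes $Q_x$ with $x\in x_0+(\ell-\sqrt\ell)\mathbb Z^d$. There are real functions $\chi_x\in C_c^\infty(Q_x)$ with $\sum\chi_x^2=1$ and $\sum|\nabla\chi_x|^2\le C/\ell$. Since $\sum\chi_x[D,\chi_x]=0$, we have
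$$\sum_x\|D(\chi_xw)\|^2=\|Dw\|^2+\sum_x\|[D,\chi_x]w\|^2\le\|Dw\|^2+C\ell^{-1}\|w\|^2,$$
whatever $W$ is. By the min-max principle, $\cN(\lambda;K_y-sB)$ is at most the sum of the Dirichlet counting functions of these cubes at $\lambda+C/\ell$. We average over $x_0$ again.

In both cases a cube can contribute only if $V_y\le3$ somewhere on it. On such a cube, $V_y$ differs from $V_y(x)$ by at most $C\omega\ell=C/\ell$. This proves \eqref{eq:bracket}.

Now $\tr F(K)=-\int F'(\lambda)\cN(\lambda;K)\,d\lambda$, and only $-\sigma\le\lambda\le1-4\sigma$ matters for our operators. So \eqref{eq:bracket} implies
$$|u(s)-v(s)|\le C\ell^{-1/2}Z(y).$$
By Corollary~\ref{cor:deriv} and \eqref{eq:bracket}, the derivatives of $u$ and $v$ of order $d+1$ are at most $CZ(y)$ on the interval $|s|\le\sigma/(2d)$. The interpolation inequality for intermediate derivatives then gives
$$|u^{(d)}(0)-v^{(d)}(0)|\le C\ell^{-\kappa}Z(y),\qquad\kappa\coloneqq\frac1{2(d+1)} .$$
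On the other hand, by \eqref{eq:index} and Taylor's formula,
$$mF(0)=u(\omega)=\frac{\omega^d}{d!}u^{(d)}(0)+O\big(\omega^{d+1}Z(y)\big).$$
Write $J_x(t)\coloneqq J(F(\cdot+t),P_x)$. We have shown that
\begin{equation}\label{eq:local}
 mF(0)=\omega^d\ell^{-d}\int_{\R^d}J_x\big(\omega^2|x-y|^2\big)\,dx+O\big(\ell^{-\kappa}\omega^dZ(y)\big).
\end{equation}
Note that $J_x(t)=0$ for $t\ge1$, and that $|J_x(t)|\le C\cN(1-\sigma;P_x)$ for $t\ge0$ by Corollary~\ref{cor:deriv}.

\smallskip
\emph{Step 3: averaging over the center.}
If $f\ge0$ is nonincreasing, then Dirichlet bracketing inside $Q$, averaged over $x_0$ as above, gives
\begin{equation}\label{eq:super}
 \ell^{-d}\int_{\{x\,:\,Q_x\subseteq Q\}}\tr f(P_x)\,dx\le\tr f(P).
\end{equation}
Choose $\chi\colon\R^d\to[0,1]$ with Lipschitz constant $\ell^{-4}=\omega^2$, equal to $0$ within distance $\ell^4$ of $\R^d\setminus Q$ and equal to $1$ beyond distance $2\ell^4$. Then $\int\chi\ge(L-4\ell^4)^d$, and $Q_x\subseteq Q$ whenever $x$ is within $1/\omega$ of the support of $\chi$.

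Multiply \eqref{eq:local} by $\chi(y)$, integrate, and substitute $y=x+\xi/\omega$. By \eqref{eq:super}, we get
$$mF(0)\int\chi=\ell^{-d}\iint J_x(|\xi|^2)\,\chi(x+\xi/\omega)\,d\xi\,dx+O\big(\ell^{-\kappa}\cN(1-\sigma;P)\big).$$
Only $|\xi|\le1$ contributes, and there $|\chi(x+\xi/\omega)-\chi(x)|\le\omega$. So we may replace $\chi(x+\xi/\omega)$ by $\chi(x)$ within the same error. By linearity,
$$\int_{\R^d}J_x(|\xi|^2)\,d\xi=J(G,P_x).$$
Hence \eqref{eq:key} and \eqref{eq:super} yield
\begin{align*}
 mF(0)\,(L-4L^{4/5})^d&\le(1+\eta)^d\tr g(P)+C\ell^{-\kappa}\cN(1-\sigma;P)\\
 &\le\big((1+\eta)^d+C\sigma^{-1}\ell^{-\kappa}\big)\,p\tr(1-D^2_Q)_+ .
\end{align*}
Finally, $mF(0)=rp\,(2\pi)^{-d}\int g(|\xi|^2)\,d\xi$. Let $L\to\infty$, and then let $\sigma\to0$ and $g(\lambda)\to(1-\lambda)_+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An admissible function has the form $g(\lambda)=\int(E-\lambda)_+\,d\mu(E)$ with the positive measure $\mu=g''$. By Fatou's lemma, applied along any sequence of pairs $(h,D)$, it suffices to treat $g(\lambda)=(E-\lambda)_+$.

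Given $\eta>0$, choose finitely many disjoint coordinate cubes in $\Omega$ that cover all of it except for a set of volume $\eta$. We can arrange that on each cube $V$ oscillates by at most $\eta$, the volume density differs from $1$ by at most $\eta$, and $dx_j=\sum a_{jk}\xi_k$ for an orthonormal coframe with $\|a-1\|\le\eta$. We also require the closure of each cube to lie in its chart. None of these choices depends on $D$.

Let $Q$ be one of the cubes, and let $l$ be its side. The $c(\xi_k)$ make the bundle into a bundle of modules over a fixed Clifford algebra. The multiplicity bundles of the irreducible modules are trivial near $\overline Q$, so there is a smooth unitary frame in which the $c(\xi_k)$ are constant. After conjugation with the square root of the volume density, $D$ has the form \eqref{eq:model} on $Q$. Extend $W$ by zero, and extend $a$ by composing it with the nearest point projection onto $\overline Q$. This gives an element of $\mathfrak D_\eta$.

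Let $E'\coloneqq E-\sup_QV$ and suppose that $E'>0$. The dilation by $\sqrt{E'}/h$ turns $hD/\sqrt{E'}$ into another element of $\mathfrak D_\eta$. Proposition~\ref{prop:cube}, with $L=l\sqrt{E'}/h$, shows that
$$\liminf_{h\to0}\;\inf_D\frac{h^d}{r}\tr(E'-h^2D^2_Q)_+\ge\frac{(1+\eta)^{-d}\,l^d}{(2\pi)^d}\int_{\R^d}(E'-|\xi|^2)_+\,d\xi .$$
For $E'\le0$ this is trivial. By Dirichlet bracketing we may add these inequalities. Letting $\eta\to0$ gives \eqref{eq:main}.
\end{proof}

\begin{cor}\label{cor:vw}
Let $M$ be closed, and put $w\coloneqq(2\pi)^{-d}\vol(\mathbb B^d)\vol(M)$. For every $\delta>0$ there is $k_0=k_0(M,\delta)$ with the following property. If $D$ is a Dirac operator of rank $r$ on $M$, if $\lambda_1\le\lambda_2\le\dotsb$ are the eigenvalues of $D^2$, and if $k\ge rk_0$, then
$$\frac1k\sum_{j=1}^k\lambda_j\le(1+\delta)\frac d{d+2}\Big(\frac k{rw}\Big)^{2/d}\qquad\text{and}\qquad\lambda_k\le(1+\delta)\Big(\frac{d+2}2\cdot\frac k{rw}\Big)^{2/d}.$$
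\end{cor}

\begin{proof}
Let $w'\coloneqq(1+\delta)^{-d/2}w$ and $R(E)\coloneqq\tr(E-D^2)_+$. By Theorem~\ref{thm:main} there is $E_0=E_0(M,\delta)$ such that $R(E)\ge\frac2{d+2}rw'E^{1+d/2}$ for $E\ge E_0$. Choose $k_0$ so large that both right sides exceed $E_0$. The first inequality then follows from $\sum_{j\le k}\lambda_j=\sup_E\,(kE-R(E))$, and the second from $R(\lambda_k)\le k\lambda_k$.
\end{proof}

\begin{rem}\label{rem:sharp}
(i) By Weyl's law, any fixed smooth $D$ gives equality in \eqref{eq:main} when $g$ vanishes near $+\infty$. For the same reason, the first constant in Corollary~\ref{cor:vw} is optimal on every $M$.

(ii) Let $M$ be a flat $2$-torus, and twist the spin Dirac operator by a line bundle of constant curvature $b>0$. The Landau levels give
$$\tr g(D^2)=\frac{\vol(M)}{2\pi}\cdot2b\,\Big(\frac12g(0)+\sum_{j\ge1}g(2jb)\Big).$$
This is the trapezoidal rule for the Weyl term $\frac{\vol(M)}{2\pi}\int_0^\infty g$. For $g(\lambda)=(2b-\lambda)_+^\gamma$, the ratio of the two is $(\gamma+1)/2$, however large $b$ is. So for $d=2$ the theorem fails for Riesz means of every order $\gamma<1$, and for $\gamma=1$ equality also occurs for strong fields. The first positive eigenvalue in this example shows that the second constant in Corollary~\ref{cor:vw} is optimal for $d=2$. For $d\ge3$ we know neither the least possible $\gamma$ nor the best constant for single eigenvalues.

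(iii) The idea of forcing small eigenvalues by an auxiliary twist with nonzero index is that of \cite{GL,VW}. The operator $\cD_0$ is the Bott--Dirac operator, \eqref{eq:index} is the McKean--Singer identity, and \eqref{eq:J} is modelled on the top degree part of Quillen's Chern character \cite{Qui}. The sharp constant comes from estimating this part by Theorem~\ref{thm:trace}, in place of estimating the twist by its norm.
\end{rem}

\section{Magnetic fields on Euclidean space}\label{sec:euclid}

A Dirac operator on Euclidean $\R^d$ is essentially self-adjoint on $C_c^\infty$, by local elliptic regularity and the usual cutoff argument, and we identify it with its closure. For admissible $g$, consider the measure
$$\rho_g(S)\coloneqq\tr\big(1_S\,g(D^2)\,1_S\big),\qquad S\subseteq\R^d .$$
Jensen's inequality gives $g(\|Du\|^2)\le\langle g(D^2)u,u\rangle$ for every unit vector $u$ in the domain of $D$. Summing over the eigenfunctions of $D^2_\Omega$, extended by zero, we obtain
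\begin{equation}\label{eq:jensen}
 \tr g(D^2_\Omega)\le\rho_g(\Omega).
\end{equation}

\begin{thm}\label{thm:euclid}
Let $D$ be a Dirac operator of rank $r$ on $\R^d$.
\begin{enumerate}
\item Suppose that $D$ is invariant, up to gauge transformations, under a lattice of translations with unit cell $S$. Then, for every admissible $g$,
$$\frac{\rho_g(S)}{|S|}\ge\frac r{(2\pi)^d}\int_{\R^d}g(|\xi|^2)\,d\xi .$$
\item If $D=D_A$ as in \eqref{eq:DA}, with $A$ smooth and of compact support, then
$$\tr\big(e^{-tD_A^2}-e^{-tD_0^2}\big)\ge0\qquad\text{for all }t>0 .$$
\item Without any assumption, $0\in\sigma_e(D)$. If $d$ is odd, then the spectrum of $D$ is all of $\R$.
\end{enumerate}
\end{thm}

\begin{proof}
The class of Dirac operators is preserved by translations and by rescaling. So Theorem~\ref{thm:main} for the unit cube says that
\begin{equation}\label{eq:cubes}
 \liminf_{|Q|\to\infty}\;\inf_D\frac{\tr g(D^2_Q)}{r|Q|}\ge\frac1{(2\pi)^d}\int_{\R^d}g(|\xi|^2)\,d\xi .
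\end{equation}
In case (i) the measure $\rho_g$ is periodic, so the claim follows from \eqref{eq:jensen} and \eqref{eq:cubes}.

For (ii), let $f(\lambda)\coloneqq e^{-t\lambda^2}$ and $Q\coloneqq(-L/2,L/2)^d$. Let $A_L$ be the sum of the translates of $A$ by $L\mathbb Z^d$. By (i),
$$\tr\big(1_Q(f(D_{A_L})-f(D_0))1_Q\big)\ge0 .$$
For large $L$ we have $A_L=A$ within distance $L/4$ of $Q$. Write $f=f_0+f_1$, where $\hat f_0$ is supported in $[-L/8,L/8]$ and $|f_1(\lambda)|\le CL^{-d-1}(1+\lambda^2)^{-d}$. By finite propagation speed, $f_0(D_{A_L})1_Q=f_0(D_A)1_Q$. The derivatives of $A_L$ are bounded uniformly in $L$, so by elliptic estimates the kernels of $(1+D_{A_L}^2)^{-d}$ and $(1+D_A^2)^{-d}$ are uniformly bounded. Hence replacing $A_L$ by $A$ changes the above trace by $O(1/L)$. The operator $f(D_A)-f(D_0)$ is of trace class by Duhamel's formula, and (ii) follows as $L\to\infty$.

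For (iii), apply \eqref{eq:cubes} with $g(\lambda)=(E-\lambda)_+$. For each $E>0$, every sufficiently large cube carries a unit vector $u$ with $\|Du\|^2<E$. Using disjoint cubes and letting $E\to0$, we get an orthonormal sequence with $Du_j\to0$. If $d$ is odd, then $D-\mu$ again satisfies \eqref{eq:dirac} for every real $\mu$.
\end{proof}

\begin{rem}
(i) For $g(\lambda)=t^{-1}\log(1+e^{t(E-\lambda)})$, the two sides of Theorem~\ref{thm:euclid}(i) are the pressures of the free Fermi gas with and without the field. The choice $g(\lambda)=(E-\lambda)_+$ corresponds to temperature zero.

(ii) Let $D=D_A$ be smooth and periodic up to gauge, with curvature $(F_{jk})\not\equiv0$. Then the inequality is strict for $g(\lambda)=e^{-t\lambda}$ and every $t>0$. Indeed, let $\Theta(E)\ge0$ be the difference of the two sides for $(E-\lambda)_+$. The difference for $e^{-t\lambda}$ is $t^2\int_0^\infty e^{-tE}\Theta(E)\,dE$, so if it vanishes for one $t$, it vanishes for all $t$. But the classical expansion of the heat kernel as $t\to0$ contains a positive multiple of $t^{2-d/2}\int_S\sum|F_{jk}|^2$.

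(iii) Theorem~\ref{thm:euclid}(iii) confirms the conjecture in Remark~\ref{rem:intro}(i). This qualitative statement does not need the sharp constant. It can also be extracted from the index theory of \cite{GL,VW,Roe}, and we claim no novelty of method for it.
\end{rem}

\section{Bergman spaces and decoupled weights}\label{sec:weights}

Apply \eqref{eq:cubes} to the operator $D^\varphi$ from \eqref{eq:Dphi}, with $g(\lambda)=(E-\lambda/4)_+$. Since
$$\frac1{(2\pi)^{2n}}\int_{\R^{2n}}\big(E-|\xi|^2/4\big)_+\,d\xi=c_nE^{n+1},\qquad c_n\coloneqq\frac1{\pi^n(n+1)!},$$
we obtain \eqref{eq:weighted}. If $\varphi$ is plurisubharmonic, then \eqref{eq:km} and the min-max principle show that
\begin{equation}\label{eq:degree0}
 \sum_{q=0}^n\tr\big(E-\square^\varphi_{0,q;\Omega}\big)_+\le2^n\tr\big(E-\square^\varphi_{0,0;\Omega}\big)_+
\end{equation}
for every bounded open set $\Omega$. For such weights, the sharp lower bound $c_nE^{n+1}$ therefore holds in degree zero alone.

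Let $\Pi^\varphi$ be the orthogonal projection onto the harmonic forms of all degrees. The \emph{lower density} of a measure $\rho$ on $\Cplx^n$ is $\liminf_{|Q|\to\infty}\rho(Q)/|Q|$, taken over cubes in arbitrary position.

\begin{thm}\label{thm:weights}
Let $\varphi\in C^2(\Cplx^n,\R)$ and $\mu>0$.
\begin{enumerate}
\item There is $q$ such that $0\in\sigma_e(\square^\varphi_{0,q})$. If $\varphi$ is plurisubharmonic, one can take $q=0$.
\item If $\|N^\varphi_{0,q}\|\le1/\mu$ for all $q$, then the measure $S\mapsto\tr(1_S\Pi^\varphi1_S)$ has lower density at least $2^nc_n\mu^n$.
\item If $\varphi$ is plurisubharmonic and $\|N^\varphi_{0,1}\|\le1/\mu$, then $K_\varphi e^{-\varphi}$ has lower density at least $c_n\mu^n$. In particular, $A^2(\Cplx^n,e^{-\varphi})$ has infinite dimension.
\item If $\varphi$ is plurisubharmonic and $N^\varphi_{0,1}$ is compact, then
$$\lim_{z\to\infty}\int_{\mathbb B(z,1)}K_\varphi\,e^{-\varphi}=+\infty .$$
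\item Let $\varphi(z)=\varphi_1(z')+\varphi_2(z'')$ with $z'\in\Cplx^k$, $z''\in\Cplx^{n-k}$ and $1\le k<n$. If $\varphi_1$ is plurisubharmonic, then $N^\varphi_{0,q}$ is not compact for $0\le q\le n-k$.
\end{enumerate}
\end{thm}

\begin{proof}
The first part of (i) is Theorem~\ref{thm:euclid}(iii). The second part follows in the same way from \eqref{eq:weighted} and \eqref{eq:degree0}.

In (ii) we have $(\mu-\bigoplus_q\square^\varphi_{0,q})_+=\mu\Pi^\varphi$. So the claim follows from \eqref{eq:jensen} and \eqref{eq:weighted} with $E=\mu$.

For (iii) and (iv), note that $\square^\varphi_{0,0}$, restricted to the orthogonal complement of its kernel, is unitarily equivalent to a direct summand of $\square^\varphi_{0,1}$. Also, \eqref{eq:jensen} holds in each degree separately. In case (iii), the operator $(\mu-\square^\varphi_{0,0})_+$ is therefore $\mu$ times the Bergman projection, and we conclude by \eqref{eq:weighted} and \eqref{eq:degree0}.

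In case (iv), apply Theorem~\ref{thm:main} to the unit ball and to all translates of $\varphi$. With \eqref{eq:degree0} and \eqref{eq:jensen}, this gives $E_0$ such that
$$\tr\big(1_{\mathbb B(z,1)}(E-\square^\varphi_{0,0})_+1_{\mathbb B(z,1)}\big)\ge\tfrac12c_n|\mathbb B(0,1)|\,E^{n+1}$$
for all $z$ and all $E\ge E_0$. By compactness, $(E-\square^\varphi_{0,0})_+$ differs from $E$ times the Bergman projection by an operator of finite rank. The contribution of that operator tends to $0$ as $z\to\infty$. Hence the lower limit of the integral in (iv) is at least $\frac12c_n|\mathbb B(0,1)|E^n$, and $E$ is arbitrary.

In (v), consider the forms that contain no differential $d\overline z_j$ with $j\le k$. They reduce $\square^\varphi_{0,q}$, which acts on them as
$$\square^{\varphi_1}_{0,0}\otimes1+1\otimes\square^{\varphi_2}_{0,q};$$
compare \cite[Section~5]{BH}. By (i) we have $0\in\sigma_e(\square^{\varphi_1}_{0,0})$. So $\sigma_e(\square^\varphi_{0,q})$ contains the spectrum of $\square^{\varphi_2}_{0,q}$, which is unbounded.
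\end{proof}

\begin{rem}
(i) By Theorem~\ref{thm:weights}(iii), the hypothesis on the Bergman space in \cite[Theorem~3.1]{BH} holds automatically when $q=1$. Part (v) with $k=1$ gives the non-compactness statement of \cite[Theorem~5.1]{BH} as soon as one summand is subharmonic. No doubling is required, and the Bergman space of that summand may be trivial.

(ii) For $\varphi(z)=\mu|z|^2$ one has $\|N^\varphi_{0,q}\|\le1/\mu$ for all $q$, the harmonic forms are the entire functions in $L^2(\Cplx^n,e^{-\varphi})$, and $K_\varphi e^{-\varphi}=(\mu/\pi)^n$. So the constant in Theorem~\ref{thm:weights}(ii) is optimal for $n=1$. We do not know the best constant for $n\ge2$. For periodic insulators in the plane, a related bound of the gap by the density was derived from a sum rule by Onishi and Fu \cite{OF}.

(iii) For the same weight, $\square^\varphi_{0,q}\ge q\mu$, while $\square^{-\varphi}_{0,q}\ge(n-q)\mu$. Hence no single degree satisfies a lower bound for all weights, and the sum over $q$ in \eqref{eq:weighted} is needed.
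\end{rem}

\end{document}
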